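# Configurations, cubics, and rational coordinates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grünbaum conjectured that every $(n_3)$ configuration of points and lines in the real plane can be redrawn with rational coordinates. We prove this conjecture. Moreover, for every connected configuration with $n\ge13$, the rational realizations are Zariski dense among the complex ones. For this, we close up a ruler construction by a Menelaus condition, which turns the realization space into a family of plane cubics. To show that the family varies enough, we repeat the construction in characteristic $2$.

## 1. Introduction

An *$(n_3)$ configuration* consists of $n$ abstract points and $n$ abstract lines, with three points on each line, three lines through each point, and at most one line through any two points. The configurations of Pappus and Desargues are the best known. A *realization* represents the configuration by distinct points and distinct lines of a projective plane, with exactly the prescribed incidences.

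General incidence structures can force irrational coordinates, as Perles' example shows [14]. Grünbaum conjectured that this never happens for $(n_3)$ configurations; see [4, 13]. Steinitz [11] showed how to arrange all the required incidences but one by a ruler construction. The last incidence, however, is a polynomial equation, and the difficulty is to solve it in rational numbers without degenerating the picture.

The conjecture has been verified case by case: for $n\le10$ see [1, 4], for $n=11,12$ see Sturmfels and White [13], and for $n=13$ see Kocay [5]. Answering a question of Sturmfels [12], Sink [10] proved that the rational realizations of each $(10_3)$ configuration are Zariski dense. He used elliptic fibrations with a section whose order is shown to be infinite by computer. This is the closest predecessor of our argument. Sparse incidence structures are also the subject of the very recent preprint [15]; we have not compared its results with ours and use none of them.

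Our starting point is the work of Pylyavskyy and Skopenkov [8] on the tiling proofs of [2, 9]. There, ratios are carried along the edges of a complex and tied together by Menelaus's theorem, and questions over $\mathbb R$ and $\mathbb C$ are decided by examining the same configuration in finite characteristic. They use this to show that certain proofs do not exist. We use it to show that rational realizations do.

### 1.1. Quick Start

Two examples display the main tools. We represent both points and lines by vectors with three coordinates. Thus $x\cdot y=0$ means incidence, $x\times y$ is the join or the meet, and $[x,y,z]$ is the determinant.

**Example 1.1** (Grassmann's cubic [3]). Fix points $u_1,u_2,u_3$ and lines $w_1,w_2,w_3$ with $u_k\notin w_k$. Collinearity of the three points $uu_k\cap w_k$ is a cubic equation $f(u)=0$ on the point $u$, and
$$f(u)=-(u_3\cdot w_3)(u\cdot w_1)(u\cdot w_2)[u_1,u_2,u]\qquad\text{for }u\in w_3.\tag{1}$$

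*Proof.* The $k$-th point is $(u\times u_k)\times w_k=(u\cdot w_k)u_k-(u_k\cdot w_k)u$. Let $f$ be the determinant of these three vectors. For $u\in w_3$, the third one is a multiple of $u$. ∎

So this Menelaus condition defines a cubic that comes with rational points. They could all be torsion points, but then the whole figure would depend on at most one parameter. The next example helps to exclude this.

**Example 1.2** (Cross-ratios in characteristic 2). Let $\varphi_1,\dots,\varphi_4$ be concurrent lines whose coordinates are polynomials with integer coefficients. If the lines stay distinct modulo $2$, that is, $\varphi_i\times\varphi_j\not\equiv0$ for $i\ne j$, then their cross-ratio is not constant.

*Proof.* Let $\xi$ be a vector of new variables and put $[ij]=[\varphi_i,\varphi_j,\xi]$. The cross-ratio is $N/D$, where $N=[13][24]$, $D=[14][23]$, and $N-D=[12][34]$. If it is constant, then $\alpha N=\beta D$ for coprime integers $\alpha,\beta$. Hence one of $N$, $D$, $N-D$ vanishes modulo $2$, a contradiction. ∎

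For instance, a harmonic quadruple has to collapse in characteristic $2$. This is the Fano configuration, used in [8] to obstruct tiling proofs.

### 1.2. Contributions

**Theorem 1.3** (Grünbaum's conjecture). *If an $(n_3)$ configuration has a realization over $\mathbb R$, then it has one over $\mathbb Q$.*

We deduce it from the known cases $n\le12$ and the following result, whose proof uses no computer calculations.

**Theorem 1.4** (Density). *For every connected $(n_3)$ configuration with $n\ge13$, the realizations over $\mathbb Q$ are Zariski dense in the variety of realizations over $\mathbb C$.*

The proof depends on the shape of the incidence graph. There are four cases, listed with the main reason for density in each:

- **Proposition 2.4:** the graph has a small cut (the two sides are glued by solving linear equations);
- **Proposition 4.2:** it has two hexagons sharing a path of length two, in a nondegenerate way (a dimension count);
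- **Proposition 4.3:** it has two hexagons sharing a path of length three (the same count, for a suitably chosen subgraph);
- **Proposition 5.1:** none of these occurs (a cross-ratio survives in characteristic $2$).

### 1.3. Organization of the paper

Section 2 treats ruler constructions and small cuts. Section 3 introduces the family of cubics and a criterion for density. Sections 4 and 5 verify the criterion and complete the proofs. The standard facts on cubics that we need are proved in Appendix A.

## 2. Foundations

### 2.1. Realizations

All graphs are finite, simple, and bipartite, with vertices of two types, *points* and *lines*. We identify a set of vertices with the subgraph it induces. Projective duality allows us to exchange the two types.

Throughout, $G$ is the incidence graph of a connected $(n_3)$ configuration. It has $2n$ vertices, all of degree $3$, and no $4$-cycles.

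**Definition 2.1.** A *weak realization* of a graph $J$ represents its vertices by distinct points and distinct lines so that adjacent vertices are incident. It is a *realization* if there are no other incidences. Weak realizations form a variety $R'(J)$, and realizations form an open subset $R(J)$. The ground field is $\mathbb C$ unless stated otherwise.

We denote a vertex and its position by the same letter. Put $d(J)=2|V(J)|-|E(J)|$. Each edge imposes one equation, so every irreducible component of $R(J)$ has dimension at least $d(J)$.

Call a variety *good* if its points with rational coordinates are Zariski dense in it. Goodness passes to open subsets and to closures of images under morphisms defined over $\mathbb Q$. Theorem 1.4 says that $R(G)$ is good.

A graph is *constructible* if its vertices can be ordered so that each has at most two earlier neighbors. Equivalently, it has no nonempty subgraph with all degrees at least $3$.

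We often use the following ordering. Let $U$ be a connected set of vertices of degree at most $3$, and let $x\in U$. List $U$ after all other vertices, by decreasing distance from $x$ within $U$. Then each vertex of $U\setminus\{x\}$ has at most two earlier neighbors. The same holds for $x$ if its degree is at most $2$; we then say that $U$ *can be put last*. In particular, proper induced subgraphs of $G$ are constructible.

**Lemma 2.2** (Steinitz's construction; cf. [6, 7, 11]). *Let $J$ be constructible, and let $R'(J)$ be nonempty over an algebraically closed field. Then $R'(J)$ is irreducible of dimension $d(J)$, and it dominates $R'(J_0)$ for each initial segment $J_0$ of the ordering. In characteristic $0$, it is birational over $\mathbb Q$ to an affine space, hence good.*

*Proof.* Adding a vertex with $k\le2$ earlier neighbors replaces the variety by an open subset of a Zariski locally trivial $\mathbb P^{2-k}$-bundle over it, defined over the prime field. ∎

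**Lemma 2.3.** *Let all degrees in $J$ be at most $3$, and let $U\subset J$ have $c$ connected components. Then the image in $R(J\setminus U)$ of any irreducible component of $R(J)$ has dimension at least $d(J\setminus U)-c$.*

*Proof.* Order each component of $U$ as above, and ignore one edge at its last vertex if necessary. This shows that the fibers have dimension at most $d(J)-d(J\setminus U)+c$. ∎

### 2.2. Small cuts

For $S\subset G$, let $\operatorname{cut}(S)$ be the number of edges leaving $S$. Counting degrees gives two facts.

- **(C1)** If $S$ is a forest with $c$ components, then $\operatorname{cut}(S)=|S|+2c$.
- **(C2)** The numbers of edges leaving $S$ from points and from lines are congruent modulo $3$.

**Proposition 2.4.** *If the vertices of $G$ split into two parts, each containing a cycle, with at most five edges between them, then $R(G)$ is good.*

*Proof.* Take such a splitting $A\sqcup B$ with the least number $k$ of edges. Then $A$ and $B$ are connected and the $k$ edges are pairwise disjoint. Otherwise we could move a component, or a vertex meeting two of these edges, to the other side.

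Let $p$ of the edges join points $P_i\in A$ to lines $\ell_i\in B$, and let the other $q$ join points $Q_j\in B$ to lines of $A$. By (C2), after possibly swapping $A$ and $B$, the pair $(p,q)$ is $(1,1)$, $(3,0)$, $(2,2)$, or $(4,1)$. Put $A^+=A\cup\{Q_1,\dots,Q_q\}$.

*Step 1: gluing.* Given realizations of $A^+$ and $B$, we look for a $3\times3$ matrix that moves each $P_i$ onto $\ell_i$ and takes the first copy of each $Q_j$ to the second. These are $p+2q$ linear equations. Where they are independent, the solutions form a vector bundle over an open subset of $R(A^+)\times R(B)$. This bundle is good by Lemma 2.2, and the solutions yielding a realization of $G$ form an open subset of it.

Hence a realization of $G$ lies in the closure of the rational ones whenever the equations are independent for its two restrictions.

*Step 2: dependent equations.* Suppose they are dependent. Then
$$\sum_i P_i\otimes c_i\ell_i+\sum_j Q_j\otimes\mu_j=0,\qquad \mu_j\cdot Q_j=0,$$
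with $N$ nonzero summands, $2\le N\le k$. Let the first and second factors of these summands span spaces of dimensions $r$ and $r'$. Then $r\ge2$, and $r+r'\le N$ by Sylvester's rank inequality.

Suppose $r'=1$. Then $N\ge3$ and at most one $c_i$ is nonzero. So $k=4$, and some $\ell_i$ is adjacent to $Q_1$ and $Q_2$. The set $B\setminus\{\ell_i,Q_1,Q_2\}$ has cut $3$ and at least three vertices. By (C1) it contains a cycle, contradicting minimality.

Thus $r'\ge2$ and $k\ge N\ge4$. Either $r=2$ and four of the points $P_i,Q_j$ are collinear, or $N=5$, $r'=2$, and $\ell_1,\dots,\ell_4$ are concurrent.

*Step 3: neither condition holds on a whole component of $R(G)$.* Put $S=A^+$ in the first case and $S=B$ in the second.

The set $G\setminus S$ is connected. This is known for $S=B$. For $S=A^+$, it has cut $6$ and at least four vertices. By (C1) and the minimality of $k\ge4$, each of its components has cut at least $3$, with equality only for a single vertex. So there is only one component.

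Add to $S$ a new vertex $z$ adjacent to the four vertices in question. Their common line or point is not a vertex of $G$, since $G$ has degree $3$. Hence we get a weak realization of $S\cup\{z\}$. In this graph $S$ can be put last, because $\operatorname{cut}(S)>4$. So the restrictions of our realizations to $S$ form a set of dimension at most $d(S)-2$. By Lemma 2.3, these realizations cannot fill a component of $R(G)$. ∎

From now on, until Section 5.2, **we assume that $n\ge13$ and that Proposition 2.4 does not apply.** Together with (C1), this gives:

> **(∗)** If $\operatorname{cut}(S)\le5$, then $S$ or $G\setminus S$ is a forest with at most three vertices.

### 2.3. Pieces

**Definition 2.5.** The *boundary* $\partial S$ of $S\subset G$ is the set of vertices outside $S$ adjacent to $S$. A *piece* of $S$ is either a component of $G\setminus(S\cup\partial S)$ or an edge joining two vertices of $\partial S$. The *feet* of a piece are the boundary vertices to which it is attached. We regard an edge as a piece with two feet and no vertices. A piece is *large* if it has at least six feet.

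**Lemma 2.6.** *Let $S$ contain a cycle.*

*(a) A piece with $k\le5$ feet has $k-2$ vertices and is attached to each foot by one edge.*

*(b) If $|S|\le16$ and $\operatorname{cut}(S)\le6$, then $\operatorname{cut}(S)=|\partial S|=6$.*

*(c) If $|S\cup\partial S|\le16$ and $\operatorname{cut}(S)\le7$, then $S$ has a large piece.*

*Proof.* (a) This is clear for an edge. Otherwise, add to the piece the feet attached to it twice. The resulting connected set has cut $k$ and is disjoint from $S$. By (∗) it is a tree, so no foot was added. Now apply (C1).

(b) Otherwise $S$, possibly with one boundary vertex added, violates (∗).

(c) At most $14$ ends of edges at $\partial S$ are available for the pieces. If no piece is large, then by (a) the pieces have at most $\frac35\cdot14<9$ vertices in total. Hence $2n\le24$, a contradiction. ∎

Note the following consequence. If $|\partial S|=6$ and we fix a large piece, then the other pieces have pairwise disjoint sets of feet and are attached to each foot once.

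### 2.4. Unwanted incidences

A *theta of type $(L_1,L_2,L_3)$* is an induced subgraph $\Theta\subset G$ consisting of two vertices $u,w$ and three internally disjoint paths between them, of lengths $L_k\ge2$. We put $H=G\setminus\Theta$. Each interior vertex of a path has exactly one neighbor in $H$, its *outer neighbor*.

Choose consecutive interior vertices $v_1,\dots,v_r$ of one path, in either direction. Choose also a vertex $c\in H$ that is not adjacent to $v_1$ and has the opposite type. The *chain graph* $H^+$ is $H\cup\{v_1,\dots,v_r\}$ with one extra edge $v_1c$. Each $v_t$ has two earlier neighbors, so a realization of $H$ extends to $H^+$ in at most one way.

**Lemma 2.7.** *The graph $H$ has a realization over every algebraically closed field. If a chain graph $H^+$ has no $4$-cycles, then:*

*(a) over every algebraically closed field, a general realization of $H$ extends to a realization of $H^+$;*

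*(b) over $\mathbb C$, every irreducible hypersurface in $R(H)$ consisting of realizations that do not extend is good.*

*Proof.* First, $H$ and $H^+$ remain constructible after adding any edge $e$. Indeed, let $S$ be the vertex set of a subgraph with all degrees at least $3$. Then $|S|\ge6$. At most two edges of the subgraph are not in $G$, so $\operatorname{cut}(S)\le4$. But $G\setminus S$ contains a cycle of $\Theta$, contradicting (∗).

Order $H$, followed by $v_1,\dots,v_r$ if present. We show by induction that $R(J)\neq\varnothing$ for each initial segment $J$. Start from a realization without the last vertex. If that vertex has fewer than two earlier neighbors, place it generically. If it has two, their join or meet differs from all earlier vertices, because there are no $4$-cycles. So $R'(J)\ne\varnothing$.

The complement $R'(J)\setminus R(J)$ is the union of the varieties $R'(J+e)$ over the new edges $e$. Each of them is empty or has dimension $d(J)-1$. Hence $R(J)\neq\varnothing$. This proves the first assertion and, by Lemma 2.2, part (a).

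For (b), let $H_t$ be the initial segment ending with $v_t$. Suppose a realization of $H$ extends to $H_{t-1}$ but not to $H_t$. As above, it extends to a weak realization of some $H_t+e$. So our hypersurface is covered by the images of finitely many good irreducible varieties of dimension $d(H)-1$. It therefore has the same closure as one of these images. ∎

**Corollary 2.8.** *Let $x\in\partial\Theta$ and $y,z\in H$ be three distinct points with no common neighbor. Then they are not collinear in a general realization of $H$, in any characteristic. Every irreducible hypersurface in $R(H)$ on which they are collinear is good. The dual statements hold for lines.*

*Proof.* If $x$ and $y$ have a common neighbor, the three points are never collinear. Otherwise apply Lemma 2.7 with $r=1$, $c=y$, and $v_1\in\Theta$ a neighbor of $x$. ∎

## 3. The cubic of a theta

### 3.1. A criterion for density

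Fix a theta, and assume by duality that $u$ is a point. Let $z_1,\dots,z_r$ be the outer neighbors along path $k$, in order from $u$ to $w$. Put $u_k=z_1$, $w_k=z_r$, and
$$T_ku=(\cdots((u\times z_1)\times z_2)\cdots)\times z_r .$$
The partial products are the positions of the interior vertices of the path. The three vertices $u_k$ are distinct, and so are the three $w_k$.

Consecutive outer neighbors are not adjacent, so $z_t\cdot z_{t+1}\ne0$ in every realization of $H$. Hence the cross product with $z_{t+1}$ is an isomorphism $z_t^\perp\to z_{t+1}^\perp$. Thus $T_k$ has kernel spanned by $u_k$ and image $w_k^\perp$.

The three paths close up at a vertex $w$ exactly when
$$f(u):=[T_1u,T_2u,T_3u]=0.$$
This is the condition of Menelaus, or dually of Ceva, on three ratios carried along the paths. Indeed,
$$[w_1,w_2,w_3]\,f=(T_1u\cdot w_2)(T_2u\cdot w_3)(T_3u\cdot w_1)+(T_1u\cdot w_3)(T_2u\cdot w_1)(T_3u\cdot w_2).$$

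Let $K$ be the function field of $R(H)$ over $\mathbb Q$, and let $E$ be the cubic $f=0$ over $K$. A line defined over $K$ is *split* if the restriction of $f$ to it is a nonzero product of linear forms over $K$.

Call $E$ *thin* if some projective transformation over $\overline K$ makes all its $K$-points and split lines defined over one subfield of transcendence degree at most $1$ over $\mathbb Q$. The next lemma is proved in Appendix A.

**Lemma 3.1.** *Suppose $E$ has three non-concurrent split lines and is either singular or not thin. Then $E(K)$ is Zariski dense in $E$.*

Here reducible and non-reduced cubics count as singular.

**Proposition 3.2** (Cubic criterion). *The variety $R(G)$ is good if some theta has the following properties:*

1. *$E$ has three non-concurrent split lines;*
2. *every irreducible hypersurface $Y\subset R(H)$ over which $f$ vanishes identically is good;*
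3. *$E$ is singular or not thin.*

*Proof.* The positions of $H$ and $u$ determine the interior vertices and then $w=T_1u\times T_2u$. This identifies $R(G)$, over $\mathbb Q$, with an open subset of the hypersurface
$$V=\{f=0\}\subset R(H)\times\mathbb P^2 .$$
A component of $V$ that does not dominate $R(H)$ has the form $Y\times\mathbb P^2$, and is good by property 2.

Each $K$-point of $E$ is a rational section of $V\to R(H)$ defined over $\mathbb Q$, and its graph is good by Lemma 2.2. By Lemma 3.1, the closure of the union of these graphs contains all the other components. So $V$ is good. ∎

Passing from infinitely many sections to density is the step also used in [10]. The following count will replace the computation of a section of infinite order.

**Lemma 3.3.** *Let $\Theta$ have $p$ pieces, with $2|\partial\Theta|-p\ge10$. Suppose that each vertex of $\partial\Theta$ is a $K$-point of $E$, a split line, or the intersection of two split lines. Then $E$ is not thin.*

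*Proof.* Apply Lemma 2.3 with $J=H$ and $U=H\setminus\partial\Theta$. It shows that the coordinates of the boundary vertices generate a field of transcendence degree at least $2|\partial\Theta|-p\ge10$. If $E$ were thin, this degree would be at most $1+\dim\mathrm{PGL}_3=9$. ∎

### 3.2. Special lines

Let $\{i,j,k\}=\{1,2,3\}$. The four *special lines of path $k$* are the following lines through $u_k$:
$$u_ku_i,\qquad u_ku_j,\qquad \{T_ku\cdot w_i=0\},\qquad\{T_ku\cdot w_j=0\}.$$
One of them is *simple* if it differs from the other three.

**Lemma 3.4.** *For a realization of $H$ over any field, the restriction of $f$ to a special line is a product of linear forms over that field. It is nonzero if the line is simple.*

*Proof.* Take $k=1$ and $i=2$. For $u=\alpha u_1+\beta u_2$, we have
$$f=\alpha\beta\,(c\cdot T_3u),\qquad c=T_1u_2\times T_2u_1 .$$
Let $u_1u_2$ be simple. Then $T_1u_2\cdot w_2\ne0$, while $T_2u_1$ is a nonzero vector in $w_2^\perp$. So $c\neq0$. Also $T_1u_2\cdot w_3\ne0$, so $c$ is not proportional to $w_3$. Finally, $u_3\notin u_1u_2$, so $T_3u$ runs over all of $w_3^\perp$. Hence the restriction is nonzero.

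On the line $T_1u\cdot w_2=0$, we have $T_1u=\gamma(u)\,w_1\times w_2$ for a nonzero linear form $\gamma$. Hence
$$f=\gamma(u)\,(T_2u\cdot w_1)(T_3u\cdot w_2).$$
The last two factors define lines through $u_2$ and $u_3$ respectively. If our line is simple, it contains neither point, so neither factor vanishes identically on it. ∎

## 4. Small thetas

Since $G$ has no $4$-cycles, three paths of lengths $(2,4,4)$ or $(3,3,3)$ with common ends and disjoint interiors always form an induced subgraph. These thetas have cut $7$ and $6$ respectively. By Lemma 2.6(c), each has a large piece, and we fix one.

### 4.1. Type (2,4,4)

Write the paths as
$$u\,v\,w,\qquad u\,x_1x_2x_3\,w,\qquad u\,x_1'x_2'x_3'\,w.$$
Denote their outer neighbors by $o$, by $a,m,b$, and by $a',m',b'$ respectively. Thus $m,m'$ are lines and the others are points. The only possible coincidences are $m=m'$, $a=b'$, and $a'=b$.

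**Lemma 4.1.** *The variety $R(G)$ is good if a theta of type $(2,4,4)$ with $p$ pieces satisfies both conditions:*

*(i) over $K$, at least three of the lines $oa,ob,oa',ob'$ are distinct, and $ab\ne a'b'$;*

*(ii) $m=m'$ or $2|\partial\Theta|-p\ge10$.*

*Proof.* We check the properties in Proposition 3.2. We have $T_1u=u\times o$ and $T_2u=(u\cdot m)\,a\times b-(a\cdot m)\,u\times b$, and similarly for $T_3$. Therefore
$$\begin{aligned}
f&=-(a\cdot m)[u,o,b]\,(u\cdot m')[u,a',b'] &&\text{for }u\in m,\\
f&=-\beta\,(b\cdot m)[o,a,b]\,(u\cdot m')[u,a',b'] &&\text{for }u=\alpha a+\beta b.
\end{aligned}\tag{2}$$
Up to sign, the same formulas hold with primed and unprimed letters exchanged.

*Property 2.* The special lines of path 1 are $oa,oa',ob,ob'$. By (i), at least two of them are simple, hence split. If $f$ vanishes identically over $Y$, then by Lemma 3.4 such a line stops being simple on $Y$. Thus three boundary points that are generally non-collinear become collinear. By Corollary 2.8, $Y$ is good.

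*Property 1.* It remains to find a split line avoiding $o$. By (2), the line $ab$ will do unless $o\in ab$ or $ab=m'$. Likewise, $a'b'$ will do unless $o\in a'b'$ or $a'b'=m$.

Suppose both fail. By (i), $o$ does not lie on both lines, so by symmetry we may assume $a'b'=m$. Then $m$ is adjacent to $a'$ and $b'$, and is not a foot of the large piece. Hence there are six other boundary vertices, all of them feet. In particular, $m'\ne m$ and $m'\ne ab$, so $m'$ is split by (2).

It also follows that $o\in ab$, so $o,a,b$ have a common neighbor by Corollary 2.8. The remaining edge at $o$ leads to the large piece. Thus $o\notin m'$, as required.

*Property 3.* Suppose $E$ is smooth, so that it contains no line. By (2), we have $m\neq m'$ and $o\notin ab\cup a'b'$. By (2) and Lemma 3.4, the lines $m,m',ab,a'b',ob,ob'$ are split. The points $o,a,a'$ lie on $E$, while $b=ab\cap ob$ and $b'=a'b'\cap ob'$. Now apply (ii) and Lemma 3.3. ∎

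**Proposition 4.2.** *If $G$ has a theta of type $(2,4,4)$ with $a,b,a',b'$ distinct, then $R(G)$ is good.*

*Proof.* Call a neighbor of $o$ *bad* if it is adjacent to two of $a,b,a',b'$. We first arrange that there is at most one bad neighbor.

Suppose there are two, $z$ and $z'$. Their neighborhoods split $a,b,a',b'$ into two pairs. Let $z$ be adjacent to $a$, and let $y$ be the third neighbor of $a$. The set $\Theta\cup\{o,a,b,a',b',z,z'\}$ has $16$ vertices and at least $21$ edges. By Lemma 2.6(b), the vertices $m,m',y$ are distinct and lie outside this set.

Pass to the theta with paths
$$v\,u\,x_1,\qquad v\,w\,x_3\,x_2\,x_1,\qquad v\,o\,z\,a\,x_1 .$$
After duality, the role of $o$ is played by $x_1'$, and the roles of $a,b,a',b'$ by the distinct vertices $x_3',m,z',y$. The neighbor $x_2'$ of $x_1'$ is not bad, because its other neighbors are $x_3'$ and $m'$.

So we may assume that there is at most one bad neighbor. No vertex has four neighbors, so Corollary 2.8 gives condition (i) of Lemma 4.1.

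For (ii), let $m\ne m'$, so that $|\partial\Theta|=7$. There are $14$ ends of edges available at the boundary, and the large piece uses at least six. If there were four more pieces, all of them would be edges, each ending at $m$ or $m'$. Then neither $m$ nor $m'$ would be a foot of the large piece, which is impossible. Hence $p\le4$, and (ii) holds. ∎

### 4.2. Type (3,3,3)

**Proposition 4.3.** *If $G$ has a theta $\Theta$ of type $(3,3,3)$, then $R(G)$ is good.*

*Proof.* Write the paths as $u\,s_kt_k\,w$. By Lemma 2.6(b), the boundary consists of three points $u_k$ and three lines $w_k$. The vertices $u_k$ and $w_k$ are not adjacent. The pieces other than the fixed large one have disjoint sets of feet.

*Case 1: some piece has exactly three feet.* Up to duality, it is a vertex $z$ adjacent to $u_1,u_2,u_3$. Consider the theta with paths
$$s_1\,u\,s_2,\qquad s_1\,t_1\,w\,t_2\,s_2,\qquad s_1\,u_1\,z\,u_2\,s_2 .$$
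The outer neighbors of $t_1,t_2,u_1,u_2$ are distinct, by Lemma 2.6(b) applied to $\Theta\cup\{u_1,u_2,u_3,z\}$. So Proposition 4.2 applies.

*Case 2: no piece has exactly three feet, and there are at most two pieces.* Here $E$ is the cubic of Example 1.1. The line $w_3$ is a foot of the large piece, so it is not adjacent to both $u_1$ and $u_2$. By (1), the restriction of $f$ to $w_3$ is nonzero for every realization of $H$. Hence property 2 of Proposition 3.2 is vacuous.

For the same reason, all three lines $w_k$ are split. They are not concurrent, by Corollary 2.8. The points $u_k$ lie on $E$, so Lemma 3.3 gives property 3.

*Case 3: no piece has exactly three feet, and there are at least three pieces.* Take two pieces besides the large one. They have at most six feet together. So one is an edge $e$, and the other, $\pi$, has two or four feet. By (C2), half of the feet of $\pi$ are points.

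Let $S$ consist of $\Theta$ and the ends of $e$. By Lemma 2.6, $|\partial S|=6$ and $S$ has a large piece. Also, $\pi$ remains a piece of $S$. The set $S$ has at most four pieces, and it has four only if $\partial S$ has a perfect matching.

We can avoid the latter possibility. Suppose $\partial S$ has a perfect matching. Then $\pi$ is one of its edges, and $S\cup\partial S$ has $16$ vertices and cut at most $6$. By Lemma 2.6(b), the third neighbors $y,y'$ of the ends of $\pi$ lie outside $S\cup\partial S$, and each has only one neighbor there.

Let $S'$ consist of $\Theta$ and the ends of $\pi$. Its boundary consists of $y,y'$ and four vertices of $S\cup\partial S$. A perfect matching of $\partial S'$ would have to join $y$ to $y'$, creating a $4$-cycle. Thus, after exchanging $e$ and $\pi$ if necessary, $S$ has at most three pieces.

Relabel so that $e=u_1w_2$. Since $u_3$ and $w_3$ are not adjacent, $u_2$ or $w_1$ is a foot of $\pi$. By duality, we may assume that $u_2$ is. Then $\Theta'=S\setminus\{s_2\}$ is a theta with paths
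$$s_1\,t_1\,w,\qquad s_1\,u\,s_3\,t_3\,w,\qquad s_1\,u_1\,w_2\,t_2\,w .$$
In the notation of Section 4.1, after duality, $o=w_1$, $a=b'=s_2$, $b=w_3$, and $a'$ is the third neighbor of $u_1$.

The boundary of $\Theta'$ is $\partial S$ with $u_2$ replaced by $s_2$. The vertex $u_2$ merges $\pi$ with the large piece of $S$. So $\Theta'$ has six boundary vertices and at most two pieces, which gives condition (ii) of Lemma 4.1.

It remains to check (i). The only neighbor of $a$ outside $\Theta'$ is $u_2$, and $u_2$ has an edge into the large piece of $S$. So no triple of distinct boundary vertices containing $a$ has a common neighbor. A common neighbor of $o,b,a'$ would be another piece of $S$ sharing the foot $w_1$ or $w_3$ with $\pi$, which is impossible. By Corollary 2.8, the lines $oa,ob,oa'$ are distinct and $ab\ne a'b'$. So Lemma 4.1 applies. ∎

## 5. Characteristic two

### 5.1. Graphs without small thetas

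If there are no small thetas, the paths may be long, and we no longer try to recover the boundary from the cubic. Instead, we find two independent cross-ratios.

**Proposition 5.1.** *If $G$ has no theta of type $(2,4,4)$ or $(3,3,3)$, then $R(G)$ is good.*

*Proof.* **Step 1: choosing a theta.** Let $C$ be a shortest cycle, let $g$ be its length, and put $O=\partial C$. By minimality, $C$ is induced and $|O|=g$. An edge within $O$ would give a cycle of length at most $g/2+3$, forcing $g=6$ and a theta of type $(3,3,3)$. So $O$ has no edges.

Some piece of $C$ has at least five feet. Otherwise, by Lemma 2.6(a), every vertex outside $C\cup O$ has at least two neighbors in $O$. There are then at most $g$ such vertices, and each gives a cycle of length at most $g/2+4$. Hence $g\le8$ and $2n\le3g\le24$, a contradiction.

Take three feet of this piece having the same type, say lines. Let $U$ be a minimal connected subset of the piece adjacent to all three. Two of the three feet have exactly one neighbor in $U$. This is clear if $|U|=1$. Otherwise $U$ has two vertices whose individual removal leaves it connected, and by minimality each of them is the only neighbor in $U$ of one of the feet.

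Join these two feet by a shortest path through $U$. Together with $C$, it forms a theta $\Theta$ whose branch vertices $u,w\in C$ are points. Call the third foot $m$. Let path 2 be the arc of $C$ adjacent to $m$, let path 1 be the other arc, and let path 3 be the new path. By construction, $u_3,w_3\notin U\cup O$.

Let $v_1,\dots,v_r$ be the interior vertices of path 2, with outer neighbors $z_1,\dots,z_r$. Then $m=z_h$ for some even $h$ with $1<h<r$. A line through $u_2$, taken as $v_1$, determines all the $v_t$ by projective isomorphisms.

Let $\lambda_1,\lambda_2$ be the positions of $v_{h-1}$ corresponding to the special lines $u_2u_1$ and $u_2u_3$. Let $\lambda_3,\lambda_4$ be the positions of $v_{h+1}$ corresponding to the other two special lines of path 2. The latter can be computed backwards from $v_r=w_2\times w_j$, $j=1,3$. So none of the four lines $\lambda_i$ depends on $m$.

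**Step 2: general position.** We claim that property 2 of Proposition 3.2 holds, and that a general realization of $H$, in any characteristic, satisfies:

- **(A)** the four special lines of path 1 are distinct;
- **(B)** $z_{h-1}\notin\lambda_3\cup\lambda_4$, and no $\lambda_i$ contains a neighbor $q\in H$ of $m$.

*Let $g\ge8$.* For $k\in\{1,2\}$ and $i\ne k$, form the chain graph from the whole interior of path $k$, starting at the $u$-end with $c=u_i$. Form also the one starting at the $w$-end with $c=w_i$. The extra edge replaces a path of length $3$ through $u$ or $w$, so a $4$-cycle would give a hexagon in $G$. Thus Lemma 2.7 applies. The extension consists of the positions corresponding to a special line, and its only incidences are the edges of the chain graph.

Take $k=1$ and $c=u_i$. The first vertex of the chain is not adjacent to the remaining point among $u_2,u_3$. The last vertex is not adjacent to $w_2$ or $w_3$: this could happen only for a one-vertex chain with $c\in\{w_2,w_3\}$, which gives a hexagon in $G$. Hence $u_1u_i$ is simple whenever the realization extends. Together with the symmetric argument at $w$, this proves (A). By Lemmas 3.4 and 2.7(b), it also proves property 2.

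Take $k=2$ and $c=u_i$. The vertex $v_{h-1}$ is adjacent to $q$ only if $q=z_{h-1}$, or if $h=2$ and $q=c$. These give a $4$-cycle and a hexagon in $G$, respectively. The same argument applies to $v_{h+1}$ in the chains from the $w$-end. In those chains, $v_{h+1}$ is not adjacent to $z_{h-1}$ either, because $z_{h-1}\notin\{z_{h+1},w_1,w_3\}$. This proves (B).

*Let $g=6$.* Then paths 1 and 2 have lengths $2$ and $4$. Put
$$o=u_1=w_1,\quad a=u_2=z_{h-1},\quad b=w_2,\quad a'=u_3,\quad b'=w_3 .$$
The special lines of path 1 are $oa,oa',ob,ob'$, and the lines $\lambda_i$ are $ao,aa',bo,bb'$.

No two vertices of $O$ have a common neighbor, since that would give a theta of type $(2,4,4)$. In particular, $o,a,b,a',b',q$ are distinct. Claims (A) and (B) assert that certain triples of these points are not collinear. Each such triple either contains two of $o,a,b$, or is one of
$$\{o,a',b'\},\qquad\{a,a',q\},\qquad\{b,b',q\}.$$
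A triple of the first kind has no common neighbor, as just noted. A common neighbor of $o,a',b'$ would be joined to the middle vertex of path 1 by paths of lengths $2,4,4$ through $o,a',b'$ respectively. This is excluded. The other two triples are handled by rotating the hexagon.

Now Corollary 2.8 gives (A) and (B). Together with Lemma 3.4, it gives property 2.

**Step 3: the first cross-ratio.** Let $\chi_k$ be the cross-ratio of the special lines of path $k$. We show that $\chi_1$ is not constant.

Carry out the construction of $H$ with indeterminates: define each vertex as the cross product of its earlier neighbors, replacing missing neighbors by vectors of new variables. All coordinates become polynomials over $\mathbb Z$, and so do the coordinates of the special lines. Every realization of $H$ over any field is a specialization of this construction. By (A) over $\overline{\mathbb F}_2$, the special lines of path 1 stay distinct modulo $2$. So $\chi_1$ is not constant, by Example 1.2.

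**Step 4: the second cross-ratio.** Put $H_0=H\setminus U$. The special lines of paths 1 and 2 depend only on the positions of the vertices of $H_0$. Each component of $U\setminus\Theta$ has a vertex adjacent to $\Theta$, so it can be put last in $H$. Hence $R(H)$ dominates $R(H_0)$.

In $H_0$, the line $m$ has at most one neighbor $q$. If it has none, let $q$ be a general point of the plane. In either case, we can rotate $m$ about $q$ while keeping the rest of a general realization of $H_0$ fixed. This does not change $\chi_1$.

On the other hand, $\chi_2$ is the cross-ratio of the four points $m\cap\lambda_i$. By (A), neither $u_1,u_2,u_3$ nor $w_1,w_2,w_3$ are collinear, so $\lambda_1\ne\lambda_2$ and $\lambda_3\ne\lambda_4$. Since $\lambda_1\cap\lambda_2=z_{h-1}$, claim (B) shows that all four lines are distinct and avoid $q$. So the four points are distinct for a general $m$ through $q$.

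When $m$ passes through $z_{h-1}$, the first two points merge, while the other two stay away from $z_{h-1}$. The cross-ratio then takes a degenerate value. Hence $\chi_2$ varies during the rotation. Together with Step 3, this shows that $\chi_1$ and $\chi_2$ are algebraically independent.

**Step 5: conclusion.** All special lines of paths 1 and 2 are simple over $K$, hence split. They include the three sides of the triangle $u_1u_2u_3$, which gives property 1 of Proposition 3.2. They have two algebraically independent cross-ratios, so $E$ is not thin. Property 2 was proved in Step 2. ∎

### 5.2. Proofs of the main theorems

*Proof of Theorem 1.4.* By Proposition 2.4, we may assume (∗). By Proposition 4.3, we may assume that there is no theta of type $(3,3,3)$.

Then $a,b,a',b'$ are distinct in every theta of type $(2,4,4)$. Indeed, $a=b'$ would give the three paths $u\,x_1\,a\,x_3'$, $\;u\,v\,w\,x_3'$, and $u\,x_1'x_2'x_3'$, and the case $a'=b$ is symmetric. So Proposition 4.2 or Proposition 5.1 applies. ∎

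*Proof of Theorem 1.3.* We use the following published result: every $(n_3)$ configuration with $n\le12$ that is realizable over $\mathbb R$ is realizable over $\mathbb Q$. See [1], [4, Chapter 2], and [10] for $n\le10$, and [13] for $n=11,12$.

Each connected component of the given configuration has a real realization. It has a rational one, by this result or by Theorem 1.4. Apply general rational projective transformations to the components to remove all coincidences and incidences between them. ∎

### 5.3. Further questions

Theorem 1.4 does not tell when $R(G)$ is nonempty, and it concerns only the Zariski topology.

**Problem 5.2** (Cf. [4, Section 2.6]). Is every $(n_3)$ configuration with $n\ge11$ and a $3$-connected incidence graph realizable? By Theorem 1.4 and [13], it suffices to find a complex realization.

**Problem 5.3** (Cf. [10]). Are the rational realizations dense among the real ones in the Euclidean topology?

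## Appendix A. Auxiliary results on plane cubics

*Proof of Lemma 3.1.* Each component of $E$ over $\overline K$ meets each split line, and does so only at $K$-points.

Suppose $E$ is singular. Since the three split lines are not concurrent, a line contained in $E$ has two distinct $K$-points. So it is defined over $K$. An irreducible conic contained in $E$ is then also defined over $K$, and it has a $K$-point. An irreducible singular cubic has a unique singular point, which is therefore a $K$-point. In the last two cases, projection from that point parametrizes the component over $K$. So every component has infinitely many $K$-points.

Suppose $E$ is smooth and $E(K)$ is finite. We show that $E$ is thin. Let $j$ be its $j$-invariant, and let $K_0$ be the algebraic closure of $\mathbb Q(j)$ in $\overline K$. A projective transformation over $\overline K$ brings $E$ to a Weierstrass form with coefficients in $K_0$, with a flex as the zero of the group law.

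If $P$ is one of the original $K$-points, then so is $-2P$, the third intersection of the tangent at $P$. Hence the sequence $(-2)^kP$ repeats, and $P$ is a torsion point. All torsion points have coordinates in $K_0$. Every split line is a chord through two of these points or the tangent at one of them, so it is also defined over $K_0$. Since $K_0$ has transcendence degree at most $1$, the cubic is thin. ∎
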